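# Line arrangements determined by their fundamental groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a rigidity theorem for line arrangements over a class of number fields that includes all cyclotomic fields, all towers of quadratic extensions, and some non-solvable fields. Every arrangement over such a field extends to one that is determined, up to projective equivalence and complex conjugation, by the abstract fundamental group of its complement. We deduce that there are arbitrarily large families of Galois conjugate real arrangements whose groups are pairwise non-isomorphic, although they have the same nilpotent quotients and the same profinite completion.

## 1. Introduction

An *arrangement* is a finite set $\mathcal A$ of lines in $\mathbb P^2(\mathbb C)$. We write $M(\mathcal A)$ for its complement and $G(\mathcal A)=\pi_1(M(\mathcal A))$. If $\mathcal A$ is defined over a number field $K$, each embedding $\tau:K\to\mathbb C$ gives a conjugate arrangement $\tau\mathcal A$. The conjugates have the same intersection lattice, and their groups have the same profinite completion.

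### Known results

Rybnikov [Ry] showed that the lattice does not determine the group, and a real example is given in [AGV]. Conjugate arrangements with different embedded topology were found over $\mathbb Q(\sqrt5)$ in [ACCM]. The first conjugate pair with non-isomorphic groups was found over $\mathbb Q(\zeta_5)$ in [ACGM].

Cadegan-Schlieper [Ca] introduced the loop linking number. With it he obtained cyclotomic families of unbounded size that differ in their ordered, oriented embedded topology. Guerville-Ballé [Gu] turned it into an invariant of the complement. He also found a conjugate pair with 11 lines, and a conjugate **triple** over $\mathbb Q(\zeta_7)$, with pairwise non-isomorphic groups.

This triple is the largest such family that I know of, and it is the largest recorded in Suciu's 2026 study of profinite invariants [Su]. The groups in these examples are separated by computations in nilpotent quotients. In another direction, Pop and Topaz [PT] recover the absolute Galois group from an infinite system of pro-$\ell$ arrangement groups.

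### New results

Call a number field $K$ *admissible* if it has a subfield $k$, obtained from $\mathbb Q$ by finitely many quadratic extensions, such that $K$ is generated over $k$ by

- **(R)** elements having a positive power in $k$, and
- **(D)** finite sets $S\ni0$ that are mapped into themselves by a polynomial $z^2+c$, where $c$ may depend on $S$.

Conjugates and composita of admissible fields are admissible. Quadratic towers, cyclotomic fields and the fields $\mathbb Q(\sqrt[n]{a})$ with $a\in\mathbb Q$ are admissible. Every abelian field and every cubic field lies in an admissible field.

Type (D) also gives non-solvable examples. The point $0$ has period four under $z^2+c$ when
$$c^6+3c^5+3c^4+3c^3+2c^2+1=0.$$
This polynomial is irreducible mod 3 and has irreducible factors of degrees 1 and 5 mod 13. Its Galois group is therefore doubly transitive of degree 6, and so is not solvable.

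**Theorem A.** *Let $K\subset\mathbb C$ be admissible. Every arrangement over $K$ is contained in a supersolvable arrangement $\mathcal B$ over $K$ with the following property. If $\mathcal B'$ is any complex line arrangement with $G(\mathcal B')\cong G(\mathcal B)$, then $\mathcal B'$ is projectively equivalent to $\mathcal B$ or to $\overline{\mathcal B}$.*

No assumption is made on the lattice or field of definition of $\mathcal B'$, or on the isomorphism. Below, $\gamma_j$ denotes the lower central series.

**Theorem B.** *Let $K$ be admissible. Every arrangement over $K$ is contained in a supersolvable arrangement $\mathcal B$ over $K$ such that the following hold for all embeddings $\tau,\tau':K\to\mathbb C$.*

1. *$G(\tau\mathcal B)\cong G(\tau'\mathcal B)$ if and only if $\tau'=\tau$ or $\tau'=\bar\tau$.*
2. *If $\tau'=\alpha\tau$ with $\alpha\in\operatorname{Aut}(\mathbb C)$ fixing all roots of unity, then $G(\tau\mathcal B)/\gamma_j\cong G(\tau'\mathcal B)/\gamma_j$ for every $j$.*

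**Corollary C.** *For every $N$ there are $N$ Galois conjugate, real, supersolvable arrangements with pairwise non-isomorphic groups. These groups are residually finite, have the same profinite completion, and have isomorphic quotients $G/\gamma_j$ for every $j$. All their loop linking numbers with coefficients in $\mathbb Z/n$ agree, for every $n\ge2$.*

Thus the triple of [Gu] is replaced by the largest number of distinct groups that the field allows, and loop linking numbers can miss all of these differences. The arrangements have many lines, and I do not improve the records for small arrangements. I do not prove Theorems A and B for arbitrary number fields.

### Conventions

We write $m_L$ for a positive meridian of $L$, and $\nu_{\mathcal A}(P)$ for the number of lines of $\mathcal A$ through $P$. An *antiprojective* map is a projective map composed with complex conjugation. We freely use the Dehn–Nielsen–Baer theorem, the Birman exact sequence, Nielsen–Thurston theory and Teichmüller's theorems, as in [FM].

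## 2. Monodromy

A *family* is a list $\ell_1,\dots,\ell_r$ of distinct affine functions of $x$ whose graphs are not all concurrent in $\mathbb P^2$. In particular $r\ge3$.

Let $X\subset\mathbb C$ be a finite set containing the zeros of all $\ell_i-\ell_j$ with $i\ne j$. Take $x_0\notin X$ and put $Y=\{\ell_i(x_0)\}$. The map $x\mapsto(\ell_i(x))_i$ defines the monodromy
$$\rho:\pi_1(\mathbb C\setminus X,x_0)\to\operatorname{PMod}(\mathbb C\setminus Y),$$
with values in the pure mapping class group. Let $\mathcal C$ consist of the graphs, the vertical lines over $X$, and the line at infinity. There is an exact sequence with outer action $\rho$:
$$1\to\pi_1(\mathbb C\setminus Y)\to G(\mathcal C)\to\pi_1(\mathbb C\setminus X)\to1.\tag{1}$$

**Lemma 1.** *Let $\Gamma$ be the image of $\rho$.*

(a) *The centralizer of $\Gamma$ in $\operatorname{PMod}(\mathbb C\setminus Y)$ is trivial.*

(b) *Every $\Gamma$-invariant conjugacy class in $\pi_1(\mathbb C\setminus Y)$ is represented by a power of a loop around one point of $Y\cup\{\infty\}$.*

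*Proof.* Suppose the graphs of $\ell_i,\ell_j,\ell_h$ are not concurrent. Then $(\ell_i-\ell_h)/(\ell_j-\ell_h)$ is a Möbius map, which embeds $\mathbb C\setminus X$ as a cofinite subset of $\mathbb C\setminus\{0,1\}$. Forgetting the other points therefore maps $\Gamma$ onto the pure mapping class group of the four-punctured sphere. That group is free of rank two and fixes no essential simple closed curve.

An essential simple closed curve in $\mathbb C\setminus Y$ has at least two points of $Y$ inside and at least one outside. We can choose $i,j$ inside and $h$ outside with non-concurrent graphs, since otherwise all the graphs would be concurrent. So $\Gamma$ does not fix the curve. The components of a multicurve are distinguished by the points they enclose, so $\Gamma$ preserves no nonempty essential multicurve.

(a) The group $\operatorname{PMod}(\mathbb C\setminus Y)$ is torsion-free. A nontrivial element centralizing $\Gamma$ has a $\Gamma$-invariant canonical reduction system, so it is pseudo-Anosov. Its centralizer is then virtually cyclic, but $\Gamma$ is not.

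(b) Any other invariant class gives an invariant closed geodesic. The boundary of the subsurface it fills is invariant, so it fills the whole surface. Its stabilizer is then finite, but $\Gamma$ is infinite. ∎

## 3. From abstract isomorphisms to marked isomorphisms

Let $K\subset\mathbb C$ be any number field, $\mathcal D$ an arrangement over $K$, and $\sigma:K\to\mathbb C$ an embedding. An isomorphism $G(\mathcal D)\to G(\sigma\mathcal D)$ is *marked* if it sends each $m_L$ to a conjugate of $m_{\sigma L}$. Deleting a line corresponds to killing its meridian, so a marked isomorphism induces marked isomorphisms for all subarrangements.

For a finite set of points $\mathcal P$, let $\mathcal L(\mathcal P)$ be the arrangement of all lines joining two of them.

**Proposition 2.** *Let $\mathcal D$ be an arrangement over $K$. Every finite subset of $\mathbb P^2(K)$ lies in a finite set $\mathcal P\subset\mathbb P^2(K)$, with $\mathcal D\subset\mathcal L(\mathcal P)$, that has the following property.*

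*Let $\mathcal B\supset\mathcal L(\mathcal P)$ and $\mathcal B'$ be arrangements, and let $\Phi:G(\mathcal B)\to G(\mathcal B')$ be an isomorphism. After moving $\mathcal B'$ by a projective or antiprojective map, there is an embedding $\sigma:K\to\mathbb C$ such that*

(i) *$\sigma\mathcal L(\mathcal P)\subset\mathcal B'$, and $\nu_{\mathcal B'}(\sigma P)=\nu_{\mathcal B}(P)$ for all $P\in\mathcal P$;*

(ii) *$\Phi$ induces a marked isomorphism $G(\mathcal D)\to G(\sigma\mathcal D)$.*

Step 1 of the proof follows the idea of homological rigidity in [Ry, Ma].

*Proof.* Enlarging $\mathcal D$, assume it is not a pencil. Choose non-collinear $K$-points $Q_1,Q_2,Q_3$ lying on no line of $\mathcal D$. Let $\mathcal C_i$ be $\mathcal D$ together with the lines joining $Q_i$ to the intersection points of $\mathcal D$.

Put into $\mathcal P$ the given points, the $Q_i$, two $K$-points on each line of each $\mathcal C_i$, and twelve rational points of a smooth conic. The last condition ensures that every point of $\mathcal P$ lies on at least six lines of $\mathcal L(\mathcal P)$.

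Write $K=\mathbb Q(a)$. By von Staudt's constructions of sums and products, every $K$-point is obtained by joins and intersections from the standard frame and the affine point $(a,0)$. Add to $\mathcal P$ all points used to construct the points chosen so far, and all points used to evaluate the minimal polynomial of $a$ at $a$. Then we have:

(∗) Every injection $\mathcal P\to\mathbb P^2(\mathbb C)$ preserving collinear and non-collinear triples has the form $P\mapsto g(\sigma P)$, with $g$ projective and $\sigma$ an embedding of $K$.

Indeed, after normalizing the frame, $(a,0)$ goes to $(a',0)$ with $a'$ a conjugate of $a$. This determines the images of all the other points.

*Step 1: homology.* Write
$$H^1(M(\mathcal B);\mathbb Z)=\Big\{\sum_{L\in\mathcal B} a_Le_L:\ \sum a_L=0\Big\},$$
where $a_L$ is the value on $m_L$. Let $V_P$ be the sublattice supported on the lines through $P$.

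The resonance variety is the set of $u\in H^1(M;\mathbb C)$ with $u\cup v=0$ for some $v\notin\mathbb Cu$. It depends only on the group, because $H^2(G)\to H^2(M)$ is injective. By [FY, PY], its irreducible components are the spaces $V_P\otimes\mathbb C$ with $\nu(P)\ge3$, together with linear spaces of dimension at most four.

Hence $\Psi=(\Phi^{-1})^*$ maps each $V_P$, for $P\in\mathcal P$, onto $V_{P'}$ for a unique point $P'$. This point has the same multiplicity as $P$, and $P\mapsto P'$ is injective.

Let $P,Q,R$ be distinct multiple points of any arrangement. Comparing supports gives
$$V_P\cap(V_Q+V_R)=\mathbb Z(e_{PQ}-e_{PR})$$
if the points are non-collinear and all three joining lines belong to the arrangement. Otherwise this intersection is zero.

Every pair of points in $\mathcal P$ belongs to a non-collinear triple in $\mathcal P$. It follows that all lines $P'Q'$ belong to $\mathcal B'$, and then that $P\mapsto P'$ preserves collinear and non-collinear triples. By (∗) we may assume $P'=\sigma P$. This proves (i).

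It also follows that $\Psi(e_L-e_{L'})=\pm(e_{\sigma L}-e_{\sigma L'})$ whenever $L,L'\in\mathcal L(\mathcal P)$ meet at a point of $\mathcal P$. For three lines meeting pairwise in $\mathcal P$, the three differences sum to zero, so the three signs agree. Applying this to concurrent triples and to triangles shows that the sign is constant. Complex conjugation reverses meridians, so we may assume the sign is $+$.

These differences span $H^1(M(\mathcal L(\mathcal P));\mathbb Z)$. Therefore:

(H) $\Phi$ induces the map $m_L\mapsto m_{\sigma L}$ from $H_1(M(\mathcal L(\mathcal P)))$ to $H_1(M(\sigma\mathcal L(\mathcal P)))$.

*Step 2: pencils.* For $P\in\mathcal P$, let $F_P$ be the group of the subarrangement of lines through $P$. It is free, and $H^1(F_P)=V_P$.

The kernel $N_P$ of $G(\mathcal B)\to F_P$ is finitely generated. To see this, add lines through $P$ until projection from $P$ is a fibration. Then $N_P$ is the image of the fibre group.

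The image of $\Phi(N_P)$ in $F_{\sigma P}$ is thus a finitely generated normal subgroup. It has infinite index, because $V_{\sigma P}$ vanishes on it. Such a subgroup of a free group is trivial. By symmetry, $\Phi(N_P)=N_{\sigma P}$.

*Step 3: meridians.* Let $L\in\mathcal B$, and choose $Q=Q_i\notin L$. Then $m_L\in N_Q$. The boundary of a thin tube around $L$, away from the multiple points, is a trivial circle bundle. Its group centralizes $m_L$ and surjects onto $F_Q$.

Let $g$ be the image of $\Phi(m_L)$ in $G(\sigma\mathcal C_i)$. Projection from $\sigma Q$ puts this group in a sequence (1), where the graphs are the lines of $\sigma\mathcal D$. By Step 2, $g$ lies in the fibre group and its centralizer surjects onto the base group. Its conjugacy class in the fibre group is therefore invariant under the monodromy. By Lemma 1(b), $g$ is conjugate to a power of a loop around a puncture.

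In $H_1(M(\sigma\mathcal C_i))$, the loops around the finite punctures are the linearly independent classes $m_{\sigma D}$, $D\in\mathcal D$. The loop around $\infty$ is minus their sum. So (H) shows that $g$ is conjugate to $m_{\sigma L}$ if $L\in\mathcal D$, and that $g=1$ otherwise.

The same argument applies to $\Phi^{-1}$. This proves (ii). ∎

The next three sections prove the following theorem.

**Theorem 3.** *If $K\subset\mathbb C$ is admissible, there is an arrangement $\mathcal D$ over $K$ such that a marked isomorphism $G(\mathcal D)\to G(\sigma\mathcal D)$ exists only when $\sigma$ is the inclusion.*

## 4. The transport lemma

In Sections 4–6, $\mathcal D$ is an arrangement over $K$ and $\Phi:G(\mathcal D)\to G(\sigma\mathcal D)$ is marked. Each assertion is made *for large $\mathcal D$*. This means that it holds whenever $\mathcal D$ contains a certain finite set of $K$-lines. That set may depend on the elements of $K$ named in the assertion, but never on $\sigma$, on $\Phi$, or on any chosen paths.

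Let $S\subset K$ be finite. The vertical lines over $S$ and the line at infinity have complement $(\mathbb C\setminus S)\times\mathbb C$. By the Dehn–Nielsen–Baer theorem, $\Phi$ determines an isotopy class $\beta_S$, relative to $S$, of orientation-preserving homeomorphisms of $\mathbb C$ extending $\sigma|_S$. These classes are compatible with restriction to subsets.

A *motion* of $S$ is a collection of paths $s(t)$ from $s$ to $\sigma s$, for $s\in S$, which are pairwise distinct at each time $t\in[0,1]$. A motion extends to an isotopy of $\mathbb C$ starting at the identity. Call the motion *good* if the final map lies in $\beta_S$. We use three standard facts.

- A good motion restricts to a good motion of any subset. If $|S|\le2$, every motion is good.
- A good motion extends to a good motion of any larger finite set $S'$. Indeed, let $f_t$ be its isotopy and take $f\in\beta_{S'}$. Choose an isotopy $g_t$ relative to $S$ from the identity to $f_1^{-1}f$, and use $f_tg_t$.
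- Suppose $|S|\ge2$ and two good motions of $S\cup\{a\}$ keep $S$ stationary. Then the two paths of $a$ are homotopic in $\mathbb C\setminus S$, by the Birman exact sequence.

The first part of the next proof is a group-theoretic form of the invariance of braid monodromy [ACC].

**Lemma 4 (transport).** *Let $\ell_1,\dots,\ell_r$, $X$, $x_0$ and $Y$ be as in Section 2, all defined over $K$. Take a good motion of $X\cup\{x_0\}$, and paths $\ell_i^t$ of affine functions from $\ell_i$ to $\sigma\ell_i$. Suppose that $\ell_i^t-\ell_j^t$ has no zero outside $X(t)$, for all $t$ and all $i\ne j$. Then the paths $\ell_i^t(x_0(t))$ form a good motion of $Y$.*

*Proof.* Define $\beta'_S$ in the same way as $\beta_S$, using horizontal lines. Let $\rho^\sigma$ be the monodromy of the family $(\sigma\ell_i)$. We first show that, for $f\in\beta_{X\cup\{x_0\}}$ and $h\in\beta'_Y$,
$$h\,\rho(\xi)\,h^{-1}=\rho^\sigma(f_*\xi)\qquad\text{for all }\xi\in\pi_1(\mathbb C\setminus X,x_0).\tag{2}$$

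Enlarge the family by the constant functions $y_i=\ell_i(x_0)$. Let $X^+\supset X\cup\{x_0\}$ be a finite subset of $K$ containing the zeros of all differences in the enlarged family. Let $\mathcal C^+$ be the corresponding arrangement. We require $\mathcal C^+\subset\mathcal D$.

Choose $f\in\beta_{X^+}$ to be a translation near $x_0$, and take $x_1\neq x_0$ very close to $x_0$. Use base points over $x_1$ and $f(x_1)$. After composing with an inner automorphism, $\Phi$ gives an isomorphism between the sequences (1) for $\mathcal C^+$ and $\sigma\mathcal C^+$ which equals $f_*$ on the base.

By Lemma 1(b) and homology, the isomorphism of fibre groups sends the loop around each puncture to a loop around the corresponding puncture. It is therefore induced by an orientation-preserving homeomorphism $H$ of the fibres, and $H$ intertwines the two monodromies.

Let $D_i$ and $D_i'$ be small discs around $y_i$ and $\sigma y_i$. In the fibre over $x_1$, the punctures in $D_i$ are $y_i$ and $\ell_i(x_1)$. They coincide if $\ell_i$ is constant. The monodromy of a small circle around $x_0$ is the product of the Dehn twists about the curves $\partial D_i$.

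The map $H$ conjugates this product to the analogous product for the $D_i'$. A multitwist determines its essential curves, so after an isotopy $H(D_i)=D_i'$ for all $i$. By the Alexander trick, forgetting either puncture in each twice-punctured disc then gives the same mapping class. If we keep the punctures $y_i$, this class is $\beta'_Y$. If we keep the punctures $\ell_i(x_1)$, it intertwines the monodromies of the original families. Sliding $x_1$ to $x_0$ gives (2).

Now extend the given motion to an isotopy $f_t$. The maps
$$x\longmapsto\big(\ell_i^t(f_t(x))\big)_i$$
form a homotopy of maps from $\mathbb C\setminus X$ to the configuration space of $r$ points. Its track at $x_0$ is the proposed motion of $Y$. So the class $h_1$ defined by that motion also satisfies (2). Then $h^{-1}h_1$ centralizes the image of $\rho$, and Lemma 1(a) gives $h_1=\beta'_Y$.

It remains to show that $\beta'_S=\beta_S$. We may assume $|S|\ge3$. Choose $x_0\in S$ and a good motion of $S$. Apply what we have proved to the family consisting of the function $x$ and the constants $s(t)$, for $s\in X=S\setminus\{x_0\}$. The resulting motion of $Y=S$ is the given one, so $\beta'_S=\beta_S$. ∎

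**Lemma 5.** *Let $s(t)$ be a good motion of $S$. Let $u\in K^*$ and $v\in K$, and take paths $u(t)\ne0$ from $u$ to $\sigma u$ and $v(t)$ from $v$ to $\sigma v$. Then $u(t)s(t)+v(t)$ is a good motion of $uS+v$.*

*Proof.* Assume $|S|\ge3$ and choose $x_0\in S$. Apply Lemma 4 to the function $ux+v$ and the constants $us+v$, for $s\in X=S\setminus\{x_0\}$. ∎

Call a finite set $S$ *frozen* if, for large $\mathcal D$, the embedding $\sigma$ fixes $S$ pointwise and the stationary motion of $S$ is good. Call a subfield of $K$ frozen if all its finite subsets are frozen.

## 5. The rational numbers are frozen

We need a preliminary result about braids. Fix an odd integer $n\ge3$ and put $\Sigma=\mathbb C\setminus\{1,\dots,n-1\}$. Let $\Omega_n$ be the set of homotopy classes of paths from $0$ to $n$ in $\Sigma$.

Let $Z\subset\mathbb C^{n+1}$ consist of the tuples $(z_0,\dots,z_n)$ with distinct entries, except that $z_0=z_n$ is allowed. Let $\Delta\subset Z$ be the locus $z_0=z_n$. For a path $w$ in $\Sigma$ starting at $0$, and $1\le m\le n$, define a path in $Z$ by
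$$p_m(w)=(w,\ 1+w,\ \dots,\ m-1+w,\ m,\ \dots,\ n).$$
It meets $\Delta$ exactly when $w=n$.

Regard the braid group $B_n$ as the fundamental group of the space of unordered $n$-point configurations modulo translations. The base point is $\{0,\dots,n-1\}$, and paths are multiplied from left to right. If $w$ is a loop or lies in $\Omega_n$, deleting the last coordinate of $p_m(w)$ gives a braid $b_m(w)\in B_n$. We have $b_n(w)=1$, and we put $b_0(w)=1$. By the Birman exact sequence, $b_1$ is injective on $\pi_1(\Sigma,0)$, and hence on $\Omega_n$.

Forgetting $z_0$ makes $Z$ a fibre bundle with fibre $\Sigma$ and section $\Delta$. So every path $p$ from $(0,\dots,n)$ to $\Delta$ is homotopic, with its end sliding in $\Delta$, to some $p_1(w')$. The braid
$$(p\text{ with }z_n\text{ deleted})\cdot(p\text{ with }z_0\text{ deleted})^{-1}$$
is invariant under such homotopies and equals $b_1(w')$. Thus $w'$ is unique. For $p=p_m(w)$, write $w'=e_m(w)$. This defines maps $e_m:\Omega_n\to\Omega_n$ satisfying
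$$b_1(e_mw)=b_m(w)\,b_{m-1}(w)^{-1}\qquad(1\le m\le n).\tag{3}$$

**Lemma 6.** *No nonempty finite set $T\subset\Omega_n$ satisfies $e_m(T)=T$ for all $m$.*

*Proof.* Suppose $T$ is such a set.

*Reduction to prime $n$.* Write $n=qd$ with $q$ prime. Keep the coordinates whose index is divisible by $d$, and divide them by $d$. This maps the pair $(Z,\Delta)$ for $n$ to the pair for $q$. It sends $p_{dm}(w)$ to $p_m(w/d)$ and $p_1(w)$ to $p_1(w/d)$. Hence $e_{dm}(w)/d=e_m(w/d)$, and the image of $T$ in $\Omega_q$ has the same property as $T$. So we may assume $n$ is an odd prime.

*Symmetry.* Let $R$ be the involution of $B_n$ induced by $z\mapsto-z$, and put $w^*(t)=n-w(1-t)$. Translating configurations shows that
$$R(b_m(w))=b_{n-m}(w)=b_m(w^*)^{-1}.$$
Call a braid $b$ *symmetric* if $R(b)=b^{-1}$. Since $R$ preserves the exponent sum, a symmetric braid has exponent sum zero. If $b_1(w)$ is symmetric, then $w=w^*$, and so every $b_m(w)$ is symmetric.

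For $m=(n+1)/2$, equation (3) reads $b_1(e_mw)=b_m(w)R(b_m(w))^{-1}$, which is symmetric. Since $e_m(T)=T$, it follows that $b_j(w)$ is symmetric for all $j$ and all $w\in T$.

Now apply $R$ to (3), for any $m$ and any $w\in T$. We get $b_{m-1}b_m^{-1}=b_m^{-1}b_{m-1}$. So $b_m(w)$ and $b_{m-1}(w)$ commute.

*A cyclic group.* Let $w\in T$ and $0<m<n$. The permutation of $b_m(w)$ is an $n$-cycle. As $n$ is prime, the braid is irreducible: the orbit of a reducing curve would partition the strands into blocks of equal size strictly between $1$ and $n$. It is not periodic, because a periodic braid with exponent sum zero has finite order, and $B_n$ is torsion-free. So it is pseudo-Anosov.

The centralizer in $B_n$ of a pseudo-Anosov braid is isomorphic to $\mathbb Z^2$ [GW, Theorem 1.1]. In particular, commuting pseudo-Anosov braids have the same centralizer. The centralizer contains the full twist, so its elements of exponent sum zero form an infinite cyclic group.

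Fix $w_0\in T$, and let $\langle g\rangle$ be this cyclic group for $b_1(w_0)$. Put $T_0=\{w\in T:b_1(w)\in\langle g\rangle\}$. For $w\in T_0$, the commutation relations give
$$b_m(w)=g^{k_m(w)}\quad\text{with }k_m(w)\in\mathbb Z.$$
The function $k_1$ is injective and nowhere zero on $T_0$. By (3), each $e_m$ permutes $T_0$, and
$$k_1(e_mw)=k_m(w)-k_{m-1}(w).\tag{4}$$

*Parity.* If $T_0=\{w_0\}$, summing (4) over $m$ gives $nk_1(w_0)=0$, which is false. So $|T_0|\ge2$.

Consider the loops $ww_0^{-1}$ with $w\in T_0$. They generate an infinite cyclic subgroup of $\pi_1(\Sigma,0)$, because $b_1$ embeds that subgroup in $\langle g\rangle$. Each $b_m$ is a homomorphism from this subgroup to $\langle g\rangle$. Hence there are rational numbers $a_m$, with $a_0=a_n=0$, such that
$$k_m(w)-k_m(w_0)=a_m\big(k_1(w)-k_1(w_0)\big)\qquad(w\in T_0).$$
By (4), an affine map of slope $a_m-a_{m-1}$ permutes the finite set $k_1(T_0)$. This set has at least two elements, so the slope is $\pm1$. The $n$ slopes sum to $a_n-a_0=0$, which is impossible because $n$ is odd. ∎

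**Proposition 7.** *The field $\mathbb Q$ is frozen.*

*Proof.* By Lemma 5, it suffices to show that $I_n=\{0,\dots,n\}$ is frozen for all $n$. We use induction. The case $n\le1$ is clear.

*The case $n=2$.* Take a good motion of $\{-1,0,1\}$ in which $\pm1$ are stationary and $0$ follows a loop $\delta$. By Lemma 5, the loop $-\delta$ also gives a good motion, so $\delta\simeq-\delta$. Negation exchanges the two free generators of $\pi_1(\mathbb C\setminus\{\pm1\},0)$, so it fixes only the identity. Thus $\delta$ is trivial.

*The case of even $n\ge4$.* Consider the family consisting of $x$, $n-x$ and the constants $1,\dots,n-1$. All zeros of differences lie in $X=\{1,\dots,n-1\}$. For $x_0=0$ we get $Y=I_n$. Apply Lemma 4 with stationary data.

*The case of odd $n\ge3$.* The set $X=\{1,\dots,n\}$ is frozen by induction and Lemma 5. So there is a loop $\delta$ at $0$ in $\Sigma\setminus\{n\}$ such that $p_1(\delta)$ is a good motion of $I_n$. Since $I_{n-1}$ is frozen, $\delta$ lies in
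$$N=\ker\big(\pi_1(\Sigma\setminus\{n\},0)\to\pi_1(\Sigma,0)\big).$$
We must show that $\delta=1$.

Fix $1\le m\le n$. Apply Lemma 4, with this $X$ and $x_0=0$, to the functions $x+i$ for $0\le i<m$ and the constants $m,\dots,n$. It shows that $p_m(\delta)$ is good. So the pure braids $p_m(\delta)$ and $p_1(\delta)$ differ by a power of the full twist. Since $n\ge3$, we can choose $0\le i<n$ with $i\ne0,m-1$. Strands $i$ and $i+1$ have linking number zero in both braids. Therefore
$$p_m(\delta)=p_1(\delta)\quad\text{in }\pi_1(Z\setminus\Delta).\tag{5}$$

By the exact sequences of the bundles that forget $z_0$, the map $p_1$ sends $N$ isomorphically onto the kernel $N'$ of $\pi_1(Z\setminus\Delta)\to\pi_1(Z)$. Also $p_m(N)\subset N'$, since $p_m$ comes from a map $\Sigma\to Z$. So $E_m=p_1^{-1}p_m$ is an endomorphism of $N$, and it fixes $\delta$ by (5).

The group $N$ is the fundamental group of the universal cover of $\Sigma$ with the preimages of $n$ removed. It is free, and $N^{\mathrm{ab}}=\mathbb Z[\Omega_n]$. The basis element $w$ is represented by a loop $\xi_w$ that follows $w$, circles $n$ positively, and returns.

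The loop $p_m(\xi_w)$ is a positive meridian of $\Delta$ with tail $p_m(w)$. By the definition of $e_m$, it is conjugate to $p_1(\xi_{e_mw})$ by a loop that is null-homotopic in $Z$, that is, by an element of $N'$. Hence $E_m$ acts on $N^{\mathrm{ab}}$ by $w\mapsto e_m(w)$.

Suppose $\delta\ne1$. By Magnus's theorems on free groups, $\delta$ has a nonzero leading term in some
$$\gamma_jN/\gamma_{j+1}N\subset\mathbb Z[\Omega_n]^{\otimes j}.$$
Let $T$ be the nonempty finite set of elements of $\Omega_n$ occurring in this tensor. The tensor is fixed by $e_m^{\otimes j}$, so $T\subset e_m(T)$. Finiteness gives $T=e_m(T)$ for every $m$. This contradicts Lemma 6. ∎

## 6. Algebraic numbers

Let $k\subset K$ be a frozen subfield, and let $W\subset K$ be a $k$-subspace containing $1$. A *linear path* on $W$ is a path of $k$-linear maps $\lambda_t:W\to\mathbb C$ from the inclusion to $\sigma|_W$, with $\lambda_t(1)=1$ for all $t$.

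**Lemma 8.** *Every finite $S\subset W$ has a good motion of the form $\lambda_t|_S$, with $\lambda_t$ a linear path on $W$.*

*Proof.* We use induction on $\dim_kW$. The case $W=k$ is the hypothesis on $k$.

Let $W=W_0\oplus ka$ with $1\in W_0$. Enlarge $S$ so that it contains $0,1,a$. Write its elements as $u_ia+v_i$, with $u_i\in k$ and $v_i\in W_0$. The functions $\ell_i=u_ix+v_i$ form a family, since they include $0$, $1$ and $x$. Let $X\subset W_0$ consist of the $v_i$ and the zeros $(v_j-v_i)/(u_i-u_j)$ for $u_i\ne u_j$.

By induction, some linear path $\lambda_t$ on $W_0$ gives a good motion of $X$. Extend this motion by a path $a(t)$ to a good motion of $X\cup\{a\}$, and set $\lambda_t(a)=a(t)$. The functions $u_ix+\lambda_t(v_i)$ satisfy the hypothesis of Lemma 4 with $x_0=a$. So $\lambda_t|_S$ is good. ∎

The next lemma uses the tangent lines to a parabola to pass from linear maps to squares. Write $S^2=\{s^2:s\in S\}$.

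**Lemma 9.** *Let $S\subset K$ be finite, with $0\in S=-S$. There is a linear path $\lambda_t$ on $K$ such that the paths $\lambda_t(s)$ form a good motion of $S$ and the paths $\lambda_t(s)^2$ form a good motion of $S^2$.*

*Proof.* We may assume $|S|\ge5$. Choose one element $s_i$ from each set $\{s,-s\}\subset S$, and put $\ell_i=s_i^2-s_ix$. Then
$$\ell_i-\ell_j=(s_i-s_j)(s_i+s_j-x).$$
No three graphs are concurrent, and the set $X=\{s_i+s_j:i\ne j\}$ does not contain $0$. Take a linear path that is good on $S\cup X$. Apply Lemma 4 with $x_0=0$ and $\ell_i^t=\lambda_t(s_i)^2-\lambda_t(s_i)x$. ∎

**Proposition 10.** *If $k$ is frozen and $a\in K$ satisfies $a^2\in k$, then $k(a)$ is frozen.*

*Proof.* Assume $a\notin k$. Let $Q=-Q$ be any finite subset of $k$ containing $0$ and $1$. Apply Lemma 9 to $Q\cup\{\pm a\}$. The points of $Q$ are stationary, and $Q^2\cup\{a^2\}$ is frozen. So $\lambda_t(a)^2$ is a null-homotopic loop in $\mathbb C\setminus Q^2$.

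Squaring is a covering map $\mathbb C\setminus Q\to\mathbb C\setminus Q^2$. Hence $\lambda_t(a)$ is a null-homotopic loop in $\mathbb C\setminus Q$. Thus $\sigma a=a$ and $Q\cup\{a\}$ is frozen.

In the proof of Lemma 8 with $W_0=k$, we may therefore take $a(t)$ constant. It follows that every finite subset of $k\oplus ka$ is frozen. ∎

The next argument is a winding number argument in the spirit of [Ca, Gu].

**Proposition 11.** *If $k$ is frozen and $a\in K^*$ satisfies $a^n\in k$ for some $n\ge1$, then $\sigma a=a$.*

*Proof.* For $u\in K^*$, take a good motion of $\{0,1,u\}$ with $0$ and $1$ stationary, and put
$$\theta(u)=\int_{u(t)}\frac{dz}{z}.$$
This does not depend on the motion, and $e^{\theta(u)}=\sigma(u)/u$.

Take a good motion of $\{0,1,u,uv\}$ with $0$ and $1$ stationary, and divide it by $u(t)$. The result is good by Lemma 5. Hence $\theta(v)=\theta(uv)-\theta(u)$. Finitely many uses of this identity give $n\theta(a)=\theta(a^n)$, which is zero because $k$ is frozen. So $\sigma a=a$. ∎

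The last case adapts the uniqueness argument in Thurston's theorem on postcritically finite maps [DH].

**Proposition 12.** *Let $f(z)=z^2+c$, and let $S\subset K$ be finite with $0\in S$ and $f(S)\subset S$. Then $\sigma$ fixes $S$ pointwise.*

*Proof.* We may assume $S=-S$ and $S\ne\{0\}$. Put $A=f(S)$, so that $c\in A\subset S$ and $|A|\ge2$. Take $\lambda_t$ from Lemma 9 with $k=\mathbb Q$, and put $f_t(z)=z^2+\lambda_t(c)$. By Lemma 5, the paths $f_t(\lambda_t(s))$ form a good motion of $A$.

Extend this motion to an isotopy $h_t$. It carries the critical value of $f$ to that of $f_t$. It therefore lifts to an isotopy $\tilde h_t$, starting at the identity, with $f_t\tilde h_t=h_tf$. By continuity, $\tilde h_t(s)=\lambda_t(s)$ for $s\in S$. Thus $h_1\in\beta_A$ and $\tilde h_1\in\beta_S$.

Isotope $h_1$ relative to $A$ to the extremal quasiconformal map $h\in\beta_A$, and lift this isotopy. We obtain $\tilde h\in\beta_S$ with $f_1\tilde h=hf$. Since $A\subset S$, the map $\tilde h$ also lies in $\beta_A$. It has the same dilatation as $h$. By Teichmüller's uniqueness theorem, $\tilde h=h$. (If $|A|=2$, both are the unique affine map in the class.)

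Suppose $h$ is not conformal. Its Beltrami coefficient is then a positive constant times $\bar q/|q|$, where $q\ne0$ is a quadratic differential on the sphere with at most simple poles. The equation $f_1h=hf$ forces $f^*q$ to be a positive multiple of $q$. This is impossible, because
$$\operatorname{ord}_\infty f^*q=2\operatorname{ord}_\infty q+2>\operatorname{ord}_\infty q.$$

So $h$ is an affine map conjugating $z^2+c$ to $z^2+\sigma c$. Comparing coefficients shows that $h$ is the identity. Since $h=\tilde h$ extends $\sigma|_S$, the result follows. ∎

*Proof of Theorem 3.* The subfield $k$ in the definition of admissibility is frozen, by Propositions 7 and 10. By Propositions 11 and 12, $\sigma$ fixes the generators of types (R) and (D). Finitely many generators suffice, so one large $\mathcal D$ works for all of them. ∎

## 7. Proofs of the main results

*Proof of Theorem A.* Take $\mathcal D$ as in Theorem 3, enlarged to contain the given arrangement. Take $\mathcal P$ from Proposition 2, and choose $O\in\mathcal P$. Let $\mathcal B$ be $\mathcal L(\mathcal P)$ together with all lines joining $O$ to its other intersection points. Then $O$ is a modular point, so $\mathcal B$ is supersolvable.

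Suppose $G(\mathcal B')\cong G(\mathcal B)$. By Proposition 2 and Theorem 3, after a projective or antiprojective map we have
$$\mathcal L(\mathcal P)\subset\mathcal B',\qquad \nu_{\mathcal B'}(O)=\nu_{\mathcal B}(O)=:v+1.$$
The first Betti numbers agree, so $|\mathcal B'|=|\mathcal B|$. Hence the two arrangements have the same lines not passing through $O$. Let $r$ be the number of these lines.

The second cohomology of an arrangement complement is spanned by products of degree one classes [OT]. Since $H^2(G)\to H^2(M)$ is injective, $b_2(M)$ is the rank of the cup product on $H^1(G)$. It is therefore a group invariant.

Send a line of $\mathcal L(\mathcal P)$ through $O$ to infinity. Then $b_2(M)=\sum(\nu(P)-1)$, summed over the affine intersection points [OT]. For both arrangements, the points on the $v$ affine lines through $O$ contribute $vr$. The arrangement $\mathcal B$ has no other affine intersection points, so neither does $\mathcal B'$.

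Thus $\mathcal B'$ contains every line joining $O$ to an intersection point of $\mathcal L(\mathcal P)$. So $\mathcal B\subset\mathcal B'$, and the two are equal. ∎

*Proof of Theorem B.* Write $K=\mathbb Q(a)$ with $a\ne0,1$. Choose collinear $K$-points $P_1,\dots,P_4$ with cross-ratio $a$.

For each embedding $\tau$, apply Theorem 3 and Proposition 2 to the admissible field $\tau K$. Write the resulting point set as $\tau\mathcal P_\tau$, where we arrange that $\mathcal P_\tau$ contains the $P_i$. Start with the union of the given arrangement and all the $\mathcal L(\mathcal P_\tau)$.

Add general $K$-lines through the $P_i$ until their four multiplicities are distinct and exceed all other multiplicities. Next choose a $K$-point $O$ on none of the lines, and join it to all intersection points. This raises every existing multiplicity by one. Finally add general $K$-lines through $O$ until its multiplicity is strictly the largest. The result $\mathcal B$ is supersolvable, and each $P_i$ is the only point of its multiplicity.

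(1) Suppose $G(\tau\mathcal B)\cong G(\tau'\mathcal B)$. By Proposition 2 and Theorem 3, some projective or antiprojective map sends each $\tau P_i$ to a point of $\tau'\mathcal B$ of the same multiplicity. That point is $\tau'P_i$. Comparing cross-ratios gives $\tau'a=\tau a$ or $\tau'a=\overline{\tau a}$. The converse holds because complex conjugation is a homeomorphism.

(2) We use an adelic argument in the style of Pickel [Pi]. Put $N=G(\tau\mathcal B)/\gamma_j$ and $N'=G(\tau'\mathcal B)/\gamma_j$, with $j\ge2$. These groups are torsion-free, because the lower central factors of a supersolvable arrangement group are free abelian [FR].

Let $U$ and $U'$ be their Mal'cev completions, which are unipotent groups over $\mathbb Q$, and let $\mathbb A_f$ denote the finite adeles. The profinite completion $\widehat{N'}$ is an open subgroup of $U'(\mathbb A_f)$, and $\widehat{N'}\cap U'(\mathbb Q)=N'$. Let $I$ be the $\mathbb Q$-variety of isomorphisms $U\to U'$ that induce $m_L\mapsto m_{\alpha L}$ on abelianizations.

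The automorphism $\alpha$ induces an isomorphism of the profinite completions of the two arrangement groups. On abelianizations this is $m_L\mapsto m_{\alpha L}$ multiplied by the cyclotomic character of $\alpha$ (see [Su, §1.4]), which here equals $1$. We thus obtain a point of $I(\mathbb A_f)$ carrying $\widehat N$ onto $\widehat{N'}$.

In particular $I$ is nonempty, so it is a torsor under a unipotent group. It is therefore an affine space over $\mathbb Q$, and $I(\mathbb Q)$ is dense in $I(\mathbb A_f)$. The points sending a finite generating set of $N$ into $\widehat{N'}$ form a nonempty open subset of $I(\mathbb A_f)$. A rational point of this subset gives an injection $N\to N'$ that is onto on abelianizations. As $N'$ is nilpotent, this map is an isomorphism. ∎

*Proof of Corollary C.* Take distinct primes $q_1,\dots,q_s$ with $2^s\ge N$. The real field $K=\mathbb Q(q_1^{1/4},\dots,q_s^{1/4})$ is a quadratic tower.

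Each $\sqrt{q_i}$ lies in $\mathbb Q^{\mathrm{ab}}$. For squarefree $d>1$, the field $\mathbb Q(d^{1/4})$ is not normal, so $d^{1/4}\notin\mathbb Q^{\mathrm{ab}}$. By Kummer theory, all $2^s$ sign changes $q_i^{1/4}\mapsto\pm q_i^{1/4}$ are induced by automorphisms of $\mathbb C$ fixing $\mathbb Q^{\mathrm{ab}}$. They give $2^s$ real embeddings of $K$, to which both parts of Theorem B apply.

By (1) in Section 2, the groups are semidirect products of finitely generated free groups, so they are residually finite. Their profinite completions agree because the arrangements are conjugate. Finally, Galois conjugation acts on loop linking numbers with values in $\mathbb Z/n$ through its action on the $n$-th roots of unity ([Ca, §3.3.4], recalled in [Gu, §1]). That action is trivial here. ∎
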